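\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clam}{Claim}
\newtheorem{thme}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\btr}{\mathbf{1}}
\newcommand{\ovl}{\overline}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cb}{\mathrm{cb}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
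\DeclareMathOperator{\QN}{QN}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[Quasi-normalizers and amenability]{Quasi-normalizers of amenable subalgebras and amenability of C$^*$-tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the weak compactness theorem of Ozawa and Popa from normalizers to quasi-normalizers.
It follows that the Popa--Vaes dichotomy for crossed products by hyperbolic groups holds for the quasi-normalizer of any amenable subalgebra.
In particular, in the von Neumann algebra of a hyperbolic group, a diffuse amenable subalgebra has an amenable quasi-normalizer.
As a second application, we confirm a conjecture of Popa: a standard invariant is amenable exactly when each of its realizations contains an extremal hyperfinite subfactor as a non-degenerate commuting square.
\end{abstract}

\maketitle

\section{Introduction}
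This paper concerns amenable subalgebras that are normalized by bimodules rather than by unitaries.
We prove a weak compactness theorem for them and apply it to two subjects: discrete inclusions and the amenability of C$^*$-tensor categories.

Let $Q\subset M$ be finite von Neumann algebras.
The \emph{quasi-normalizer} $\QN_M(Q)$ is the $*$-algebra of all $x\in M$ such that
$Qx\subset\sum_i x_iQ$ and $xQ\subset\sum_i Qx_i$ for finitely many $x_i\in M$.
When it generates $M$, the inclusion is said to be \emph{quasi-regular}.
The discrete inclusions of \cite{ILP} between II$_1$ factors are quasi-regular, and so are crossed products by discrete Kac algebras.
Tomatsu \cite{To} showed that a full factor has no proper discrete subfactor whose associated category is amenable and acts centrally freely.
We study the complementary situation, where the subalgebra is amenable and the category is arbitrary.

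For normalizers the picture is well understood.
Ozawa and Popa \cite{OP} proved that the normalizer of a diffuse amenable subalgebra of a free group factor generates an amenable algebra.
Chifan and Sinclair \cite{CS} extended this to hyperbolic groups, and Popa and Vaes \cite{PV1,PV2} to arbitrary trace preserving actions of these groups.
Boutonnet, Houdayer and Vaes \cite{BHV} treated stable normalizers.
All these proofs rest on weak compactness \cite{OP,Oz12}.
As Popa points out in \cite[Remark 5.3]{Po18}, the lack of such results for quasi-normalizers is an obstacle in subfactor theory.
Our first result removes it.

\begin{thme}\label{thme:dichotomy}
Let $\Gamma$ be a countable weakly amenable bi-exact group, for instance a hyperbolic group.
Let $\Gamma$ act on a tracial von Neumann algebra $B$ preserving the trace, and put $M=B\rtimes\Gamma$.
For every amenable von Neumann subalgebra $Q\subset M$, either $Q\prec_M B$, or $\QN_M(Q)''$ is amenable relative to $B$.
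\end{thme}

\begin{thme}\label{thme:solid}
Let $\Gamma$ be as in Theorem \ref{thme:dichotomy}.
\begin{enumerate}
\item If $Q\subset L(\Gamma)$ is diffuse and amenable, then $\QN_{L(\Gamma)}(Q)''$ is amenable.
\item If $\Gamma$ is non-amenable, then every amenable quasi-regular subalgebra $Q$ of $M=B\rtimes\Gamma$ satisfies $Q\prec_M B$.
\end{enumerate}
\end{thme}

Thus the factor of a non-elementary icc hyperbolic group has no hyperfinite discrete subfactor, whatever the associated tensor category may be.
For free groups, Theorem \ref{thme:solid} (1) is known.
It follows from the solution of the Peterson--Thom conjecture by random matrices \cite{Ha,BC,BoC}; see \cite{HJK}.
To our knowledge, (1) is new for general hyperbolic groups, and Theorem \ref{thme:dichotomy} is new already for free groups.

We turn to tensor categories.
Free actions of an amenable rigid C$^*$-tensor category on the hyperfinite factor are classified \cite{Po94,To}.
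Popa showed that these actions are also unavoidable: an extremal subfactor with amenable standard invariant contains a hyperfinite subfactor with the same standard invariant as a non-degenerate commuting square \cite[Theorem 2.10]{Po18}.
He proved the converse for groups by means of \cite{OP}, and conjectured it for standard invariants and tensor categories \cite[Remark 5.3]{Po18}.
We confirm this conjecture.

\begin{thme}\label{thme:popa}
\begin{enumerate}
\item Every non-amenable standard invariant is realized by an extremal inclusion $N\subset M$ of II$_1$ factors with separable preduals that contains no extremal inclusion of hyperfinite II$_1$ factors as a non-degenerate commuting square.
\item Every non-amenable rigid C$^*$-tensor category with countably many simple objects has a free action on a II$_1$ factor with separable predual that does not restrict to a free action on any hyperfinite subfactor.
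\end{enumerate}
\end{thme}

Restriction is understood up to inner perturbation (Definition \ref{defn:restrict}).
The examples are the free models of \cite{GJS,JSW,BHP}.
Together with Popa's theorem, (1) characterizes amenability.
We do not decide whether a non-amenable category can have a unique free action on the hyperfinite factor itself.

All three theorems come from Theorem \ref{thm:weakcompact}, whose proof has two new steps.
First, we make a completely bounded approximation of the identity almost bimodular over the quasi-normalizer.
As in \cite{Oz12}, this is done by optimizing a constant, but our constant is a supremum over all hypertraces of $Q$.
The set of hypertraces is stable under translation by a finite bimodule, and this replaces conjugation by a normalizing unitary.
Second, we expand the resulting functional along the left basis and the right basis of a bimodule.
The two expansions give a KMS condition in place of invariance, and modular theory lets us take its square root.
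The passage from Theorem \ref{thm:weakcompact} to Theorem \ref{thme:dichotomy} follows the scheme of \cite{PV1,PV2}.

Section 2 collects facts on finite bimodules and ultraproducts.
Section 3 proves the weak compactness theorem.
Theorems \ref{thme:dichotomy} and \ref{thme:solid} are proved in Section 4, and Theorem \ref{thme:popa} in Section 5.

\section{Notations and Terminology}

\subsection{General notations}
A tracial von Neumann algebra $M$ carries a faithful normal tracial state $\tau$.
Subalgebras are unital.
We write $E_Q$, $e_Q$ and $\langle M,e_Q\rangle$ for the trace preserving expectation, the Jones projection and the basic construction of $Q\subset M$.
For a functional $\zeta$ we put $(a\zeta b)(x):=\zeta(bxa)$.
We abbreviate unital completely positive to ucp.

By \cite{Po06}, $Q\not\prec_M B$ means that some net of unitaries $a_n\in Q$ satisfies $\|E_B(xa_ny)\|_2\to0$ for all $x,y\in M$.
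A subalgebra $P$ is \emph{amenable relative to $B$} if $\langle M,e_B\rangle$ has a $P$-central state extending $\tau$.
It is enough to have a $P$-central state that is normal on $M$ and faithful on $Z(P'\cap M)$ \cite[Theorem 2.1]{OP}.

We use two properties of an amenable subalgebra $Q\subset M$ \cite{Co,EL}.
The map $E_Q$ extends to a conditional expectation from $B(L^2(M))$ onto $Q$.
A representation of the algebraic tensor product $M\odot Q^\op$ that is normal on $Q^\op$ is continuous for the minimal norm.

\subsection{Admissible projections}
Let $Q\subset P$ be a quasi-regular inclusion of tracial von Neumann algebras.
Let $\Tr$ be the canonical trace of $\langle P,e_Q\rangle$ and $J$ the modular conjugation of $L^2(P)$.
Put $\cA:=Q'\cap\langle P,e_Q\rangle$.
This is the algebra of $Q$-bimodule maps of $L^2(P)$, and $J\cA J=\cA$.
For a projection $f\in\cA$ we put $\bar f:=JfJ$.

Suppose $\Tr(f)<\infty$.
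We denote by $S\mapsto S^\natural$ the trace preserving expectation from $f\langle P,e_Q\rangle f$ onto $f\cA f$.
The element $S^\natural$ is a $\|\cdot\|_{2,\Tr}$-limit of convex combinations of the operators $aSa^*$, $a\in U(Q)$.

\begin{defn}
A projection $f\in\cA$ is \emph{admissible} if there are finite families $(m_i)$ and $(n_j)$ in $P$ such that
$f=\sum_i m_ie_Qm_i^*$ and $\bar f=\sum_j n_j^*e_Qn_j$.
We call $(m_i)$ a \emph{right basis} and $(n_j)$ a \emph{left basis} of $f$.
\end{defn}

In this case
\[
f(y)=\sum_i m_iE_Q(m_i^*y)=\sum_j E_Q(yn_j^*)n_j\quad\mbox{for }y\in P,
\]
and both bases lie in $P_f:=f(P)\subset P$.
Any $S\in f\langle P,e_Q\rangle f$ maps $P$ into $P_f$, and $S=\sum_iS(m_i)e_Qm_i^*$.

\begin{lem}\label{lem:dense}
The spaces $P_f$ with $f$ admissible span a dense subspace of $L^2(P)$.
\end{lem}
\begin{proof}
Let $x\in\QN_P(Q)$ and let $f_x\in\cA$ project onto the closed span of $QxQ$.
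Then $f_x$ and $\bar f_x$ are subequivalent to finite multiples of $e_Q$.
The operator $\theta:=(xe_Qx^*)^\natural$ has support $f_x$, and $\Tr(y^*\theta y)\leq\|x\|^2\|y\|_2^2$ for $y\in P$.

Let $g_\varepsilon$ be the spectral projection of $\theta$ for $[\varepsilon,\infty)$.
Write $g_\varepsilon$ as a finite sum $\sum_iv_iv_i^*$ with $v_i=v_ie_Q\in\langle P,e_Q\rangle$, and put $m_i:=v_i(1)\in L^2(P)$.
Then $\|y^*m_i\|_2^2=\Tr(y^*v_iv_i^*y)\leq\varepsilon^{-1}\|x\|^2\|y\|_2^2$.
Hence $m_i\in P$ and $g_\varepsilon=\sum_im_ie_Qm_i^*$.
Every subprojection $g$ of $g_\varepsilon$ also has a finite right basis, namely $(g(m_i))$.

Starting from $x^*$, we similarly get $g'_\varepsilon\leq\bar f_x$.
The projections $g_\varepsilon\wedge Jg'_\varepsilon J$ are admissible.
They increase to $f_x$ as $\varepsilon\to0$, because $\Tr(f_x)<\infty$.
\end{proof}

The following operator compares the left and right dimensions of $f$:
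\[
\Delta_f:=\Big(\sum_jn_je_Qn_j^*\Big)^\natural\in f\cA f.
\]

\begin{lem}\label{lem:balanced}
Let $f$ be admissible.
\begin{enumerate}
\item One has $\Tr(\theta\Delta_f)=\Tr(J\theta^*J)$ for $\theta\in f\cA f$.
The operator $\Delta_f$ is positive, central and invertible in $f\cA f$, and $\Delta_{\bar f}=J\Delta_f^{-1}J$.
\item Let $m$ belong to a right basis of $f$.
Then there exist $t>0$ and a finite family $(w_i)$ in $P$ containing $t^{1/2}1$ and $t^{1/2}m$ such that
\[
\sum_iw_ie_Qw_i^*\in\cA,\qquad\sum_iw_iw_i^*=1,\qquad E_{Q'\cap P}\Big(\sum_iw_i^*w_i\Big)=1.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1). Both sides equal $\sum_j\langle\theta(n_j),n_j\rangle$.
The right-hand side is a trace in $\theta$, so $\Delta_f$ is central.
Applying the formula to $f$ and to $\bar f$ gives $\Delta_f\,J\Delta_{\bar f}J=f$.

(2). Let $(y_l)$ list the elements $m_i$ and $\Delta_{\bar f}^{1/2}(n_j^*)$.
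Then $S:=\sum_ly_le_Qy_l^*=f+\Delta_{\bar f}$ commutes with $Q$.
So does $c:=\sum_ly_ly_l^*$, since $\Tr(Sx)=\tau(cx)$ for $x\in P$.
For $x\in Q'\cap P$, part (1) gives $\Tr(\Delta_{\bar f}x)=\Tr(fJx^*J)$ and $\Tr(\Delta_{\bar f}Jx^*J)=\Tr(fx)$.
Hence $\Tr(Sx)=\Tr(SJx^*J)$, which says $c=E_{Q'\cap P}(\sum_ly_l^*y_l)$.
Put $t:=(1+\|c\|)^{-1}$ and take the elements $t^{1/2}1$, $t^{1/2}y_l$ and $(1-t-tc)^{1/2}$.
\end{proof}

\subsection{Ultraproducts}
Let $\cN$ be a von Neumann algebra and $\cU$ an ultrafilter.
We use the Groh--Raynaud ultrapower $\cM$ of $\cN$ \cite{Ra,AH}.
Its predual is the Banach space ultrapower $(\cN_*)_\cU$.
It acts standardly on $L^2(\cN)_\cU$, and a positive functional $(\omega_k)_\cU$ has the square root $(\omega_k^{1/2})_\cU$.
Bounded operators on $L^2(\cN)$ act on $L^2(\cN)_\cU$ as constant families.
Note that the resulting embedding of $\cN$ into $\cM$ need not be normal.

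\section{Weak compactness for quasi-normalizers}

\subsection{Statement of the theorem}
Throughout this section, $M=B\vt L$ with $B$ and $L$ tracial, and $Q\subset P\subset M$ with $Q$ amenable and quasi-regular in $P$.
We assume the following property of $L$.
\begin{itemize}
\item[(AP)] There is a net of maps on $L$, each a finite sum of maps $x\mapsto\tau(cx)a$ with $a,c\in L$, that is bounded in the cb norm and tends to the identity pointwise in $\|\cdot\|_2$.
\end{itemize}

Let $\cN_0$ be the von Neumann algebra generated by the two actions on the direct sum of all cyclic $B$-$P$-bimodules.
We denote the right action of $y\in P$ by $\vartheta(y)$, so that $\vartheta(yy')=\vartheta(y')\vartheta(y)$.
Any $B$-$Q$-bimodule $H$ sits inside the $B$-$P$-bimodule $H\otimes_QL^2(P)$.
Compression to these subspaces defines a normal conditional expectation $E_0$ from $\cN_0$ onto $B\vee\vartheta(Q)$ with $E_0(b\vartheta(y))=b\vartheta(E_Q(y))$.

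Put $\cN:=\cN_0\vt L$ and $E:=E_0\otimes\id$, and let $\pi\colon M\to\cN$ be the natural embedding.
Then $\pi(M)$ and $\vartheta(P)$ commute and generate $\cN$, and $E$ maps onto $\cN_Q:=\pi(M)\vee\vartheta(Q)$.

Let $e=e_0\otimes1$ be the Jones projection of $E$ on $L^2(\cN)=L^2(\cN_0)\otimes L^2(L)$.
If $E$ is not faithful, one first cuts down by its support, which commutes with $\cN_Q$.
The projection $e$ fixes $(\omega\circ E)^{1/2}$ for all positive $\omega\in\cN_*$.
It commutes with left and right multiplication by $\cN_Q$, and $eSe=E(S)e$ for $S\in\cN$.

Given an ultrafilter $\cU$, put $\cH:=L^2(\cN)_\cU$.
Let $\cR\subset B(\cH)$ be the von Neumann algebra generated by $e$, the left multiplications by $\vartheta(P)$, and the right multiplications by $\pi(M)$ and $\vartheta(P)$.
The left multiplications by $\pi(M)$ belong to $\cR'$.

\begin{thm}\label{thm:weakcompact}
Let $p\in P'\cap M$ be a non-zero projection.
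Then there exist an ultrafilter $\cU$ and a unit vector $\xi$ in the positive cone of $\cH$ such that:
\begin{enumerate}
\item the state $x\mapsto\langle\pi(x)\xi,\xi\rangle$ is normal on $M$, and $\pi(p)\xi=\xi$;
\item $\pi(a)\xi=\vartheta(a)\xi$ for all $a\in Q$;
\item $\langle T\pi(y)\xi,\xi\rangle=\langle\pi(y)T\xi,\xi\rangle$ for all $y\in P$ and $T\in\cR'$.
\end{enumerate}
Suppose moreover that $B=\C$, $p=1$ and $Q\subset N\subset M$, and that the maps in {\rm(AP)} commute with $E_N$ and have cb norms tending to $1$.
Then we can also arrange that $(1\otimes e_N)\xi=\xi$.
\end{thm}

\subsection{Almost bimodular approximations}
Let $\cD$ be the linear span of the maps $x\mapsto aE_B(cxd)b$ on $M$, where $a,b,c,d\in M$.
Let $\cS$ be the set of $Q$-central states on $B(L^2(M))$ that extend $\tau$.
It is not empty, since $Q$ is amenable.
For $\psi\in\cS$ and a bounded operator $V$ from $L^2(M)$ to a Hilbert space, put
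\[
\|V\|_\psi:=\psi(V^*V)^{1/2},\qquad n(V):=\sup_{\psi\in\cS}\|V\|_\psi^2.
\]
We have $\|Vx\|_\psi\leq\|V\|\|x\|_2$ for $x\in M$, and $\|Va\|_\psi=\|V\|_\psi$ for $a\in U(Q)$.

\begin{lem}\label{lem:mu}
For each $\varphi\in\cD$ there is a unique $\mu_\varphi\in\cN_*$ with
\[
\mu_\varphi(\pi(x)\vartheta(y))=\tau(\varphi(x)E_Q(y))\quad\mbox{for }x\in M,\ y\in P.
\]
If $\varphi=V^*\sigma(\cdot)W$ for a representation $\sigma$ of $M$, then $\|\mu_\varphi\|\leq\|V\|_\psi\|W\|_\psi$ for every $\psi\in\cS$.
\end{lem}
\begin{proof}
Let $\varphi(x)=aE_B(cxd)b$.
The vectors $b\otimes1$ and $a^*\otimes1$ of $L^2(M)\otimes_QL^2(P)$ define $\nu\in(\cN_0)_*$ with $\nu(\beta\vartheta(y))=\tau(a\beta bE_Q(y))$ for $\beta\in B$.
We can take $\mu_\varphi:=\pi(d)(\nu\otimes\tau)\pi(c)$.

Since $\mu_\varphi=\mu_\varphi\circ E$, the norm of $\mu_\varphi$ can be computed on $\cN_Q$.
By Kaplansky's theorem, it equals the norm of the functional $x\otimes b^\op\mapsto\tau(\varphi(x)b)$ on $M\otimes_{\min}Q^\op$.
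Now complete the space of operators from $L^2(M)$ to the space of $\sigma$ with respect to $\|\cdot\|_\psi$.
On this Hilbert space, $M$ acts on the left through $\sigma$ and $Q$ acts normally on the right.
So we have a representation of $M\otimes_{\min}Q^\op$.
Our functional is its coefficient $\psi(V^*\sigma(x)Wb)$.
\end{proof}

\begin{lem}\label{lem:translate}
Let $(w_i)$ be as in Lemma \ref{lem:balanced} (2) and $\psi\in\cS$.
Then $\psi^w:=\sum_i\psi(w_i^*\,\cdot\,w_i)$ belongs to $\cS$.
\end{lem}
\begin{proof}
The state $\psi^w$ extends $\tau$ because $\sum_iw_iw_i^*=1$.
The GNS space of $\psi$ carries a right action of $Q$ and contains $L^2(M)$ as an $M$-$Q$-subbimodule.
Compression to this subspace gives an $M$-bimodular map $\Phi\colon B(L^2(M))\to\langle M,e_Q\rangle$ with $\psi(x^*Tx)=\Tr(\Phi(T)xe_Qx^*)$.
Thus $\psi^w(T)=\Tr(\Phi(T)\sum_iw_ie_Qw_i^*)$, which is $Q$-central.
\end{proof}

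\begin{prop}\label{prop:bimodular}
There is a net $\varphi_k\in\cD$, bounded in the cb norm and tending to the identity pointwise in $\|\cdot\|_2$, with the following property.
Whenever $m$ belongs to a right basis of an admissible projection,
\[
\|\mu_{\varphi_k(\cdot\,m)}-\mu_{\varphi_k(\cdot)m}\|\to0,\qquad
\|\mu_{\varphi_k(m^*\cdot)}-\mu_{m^*\varphi_k(\cdot)}\|\to0.
\]
If the cb norms in {\rm(AP)} tend to $1$, we can take the net in {\rm(AP)} tensored with $\id_B$.
\end{prop}
\begin{proof}
Let $\Lambda$ be a bound for the cb norms in (AP).
Consider triples $(\sigma,V,W)$ such that $\sigma$ is a unital representation of $M$, $\|V\|^2\leq\Lambda$, $\|W\|^2\leq\Lambda$ and $V^*\sigma(\cdot)W\in\cD$.
For a finite set $F\subset M$ and $\varepsilon>0$, let $\kappa(F,\varepsilon)$ be the infimum of $n(V)+n(W)$ over the triples whose map is $\varepsilon$-close to the identity on $F$ in $\|\cdot\|_2$.
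Such triples exist by (AP) and Wittstock's factorization theorem.
Put $\kappa:=\sup_{F,\varepsilon}\kappa(F,\varepsilon)\leq2\Lambda$.

Choose a net of triples such that $\varphi_k:=V_k^*\sigma_k(\cdot)W_k\to\id$ and $n(V_k)+n(W_k)\to\kappa$.
We always have $n(V)+n(W)\geq2|\tau(V^*W)|$, so $\kappa\geq2$.
Hence any approximating net in $\cD$ with cb norms tending to $1$ is a possible choice.

The differences of the maps in the statement are
\[
V_k^*\sigma_k(\cdot)\big(\sigma_k(m)W_k-W_km\big)
\quad\mbox{and}\quad
\big(\sigma_k(m)V_k-V_km\big)^*\sigma_k(\cdot)W_k.
\]
By Lemma \ref{lem:mu}, it suffices to prove
\begin{equation}\label{eq:equivariant}
\inf_{\psi\in\cS}\|V_km-\sigma_k(m)V_k\|_\psi\to0
\end{equation}
and the same statement for $W_k$.
The two proofs are identical, so we treat $V_k$ and often omit the index $k$.

Take $t$ and $(w_i)$ from Lemma \ref{lem:balanced} (2), and let $0<\delta<1$.
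Since $E_{Q'\cap P}(\sum_iw_i^*w_i)=1$, there are finitely many $a_s\in U(Q)$ and convex coefficients $c_s$ such that
\[
h:=\sum_{s,i}c_sa_s^*w_i^*w_ia_s\quad\mbox{satisfies}\quad\|h-1\|_2<\delta.
\]
Put $g:=\max(h,1)^{-1/2}$.
Let $(v_\alpha)$ consist of the elements $v_{s,i}:=c_s^{1/2}w_ia_sg$ and $v_0:=(1-h)_+^{1/2}$.
Then $\sum_\alpha v_\alpha^*v_\alpha=1$, and
\begin{equation}\label{eq:vw}
\|v_0\|_2^2+\sum_{s,i}\|v_{s,i}-c_s^{1/2}w_ia_s\|_2^2\leq\|h-1\|_1\leq\delta.
\end{equation}

Put $\ovl V:=\sum_\alpha\sigma(v_\alpha^*)Vv_\alpha$.
Then $\|\ovl V\|\leq\|V\|$.
The maps $\ovl V_k^*\sigma_k(\cdot)W_k=\sum_\alpha v_\alpha^*\varphi_k(v_\alpha\,\cdot)$ belong to $\cD$ and tend to the identity.
The definition of $\kappa$ therefore gives $\psi_k\in\cS$ with
\[
\|\ovl V_k\|_{\psi_k}^2\geq n(V_k)-o(1).
\]
On the other hand, Lemma \ref{lem:translate} yields
$\sum_{s,i}c_s\|Vw_ia_s\|_\psi^2=\|V\|_{\psi^w}^2\leq n(V)$ for every $\psi\in\cS$.
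With \eqref{eq:vw}, this gives $\sum_\alpha\|Vv_\alpha\|_\psi^2\leq n(V)+3\Lambda\delta^{1/2}$.
Hence, for $\psi=\psi_k$,
\[
\sum_\alpha\|Vv_\alpha-\sigma(v_\alpha)\ovl V\|_\psi^2
=\sum_\alpha\|Vv_\alpha\|_\psi^2-\|\ovl V\|_\psi^2
\leq3\Lambda\delta^{1/2}+o(1).
\]
Applying \eqref{eq:vw} to the terms $Vv_{s,i}$, we obtain
\[
\Big(\sum_{s,i}c_s\|Vw_ia_s-\sigma(w_ia_sg)\ovl V\|_\psi^2\Big)^{1/2}\leq3\Lambda^{1/2}\delta^{1/4}+o(1).
\]
Put $V':=\sum_sc_s\sigma(a_sg)\ovl Va_s^*$.
By convexity, $\|Vw_i-\sigma(w_i)V'\|_\psi$ has the same bound for each $i$.
Using this for $w_i=t^{1/2}1$ and for $w_i=t^{1/2}m$, we get
\[
\|Vm-\sigma(m)V\|_\psi\leq3t^{-1/2}(1+\|m\|)\Lambda^{1/2}\delta^{1/4}+o(1).
\]
Since $t$ does not depend on $\delta$, \eqref{eq:equivariant} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weakcompact}}
Take the net of Proposition \ref{prop:bimodular} and a cofinal ultrafilter $\cU$ on its index set.
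Let $\cM$ be the ultrapower of $\cN$ and put $\zeta_0:=(\mu_{\varphi_k})_\cU\in\cM_*$.
Then $\zeta_0\circ\pi=\tau$.
For $x,y\in P$ we write
\[
[x,y]:=\pi(x)\vartheta(y^*).
\]
Thus $[x,y][x',y']=[xx',yy']$ and $[x,y]^*=[x^*,y^*]$.

\begin{clam}\label{cl:expand}
Let $f$ be admissible with bases $(m_i)$ and $(n_j)$.
For $\theta\in f\cA f$ one has
\[
\sum_i[m_i,\theta^*(m_i)]\,\zeta_0=\zeta_0\sum_j[n_j,\theta^*(n_j)].
\]
\end{clam}
\begin{proof}
For $y\in P$ we have
\[
\theta(y)=\sum_im_iE_Q(\theta^*(m_i)^*y)=\sum_jE_Q(y\theta^*(n_j)^*)n_j.
\]
Evaluating $\tau(\varphi(x)\theta(y))$ with these two formulas gives
\[
\sum_i\vartheta(\theta^*(m_i)^*)\,\mu_{\varphi(\cdot)m_i}=\sum_j\mu_{n_j\varphi(\cdot)}\,\vartheta(\theta^*(n_j)^*)
\quad\mbox{for }\varphi\in\cD.
\]
Note that $(n_j^*)$ is a right basis of $\bar f$.
By Proposition \ref{prop:bimodular}, for $\varphi=\varphi_k$ we may asymptotically replace $\mu_{\varphi(\cdot)m_i}$ by $\mu_{\varphi(\cdot\,m_i)}=\pi(m_i)\mu_\varphi$.
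Likewise we may replace $\mu_{n_j\varphi(\cdot)}$ by $\mu_{\varphi(n_j\cdot)}=\mu_\varphi\pi(n_j)$.
\end{proof}

Any $a\in U(Q)$ is a right basis and a left basis of $e_Q$.
Hence $[a,a]\zeta_0=\zeta_0=\zeta_0[a,a]$.

Let $z_0$ be the largest central projection of $\pi(M)''\subset\cM$ on which $\pi$ is normal.
Put $z:=z_0\pi(p)$ and $\zeta_1:=z\zeta_0z$.
The projection $z$ commutes with every $[x,y]$, so Claim \ref{cl:expand} also holds for $\zeta_1$.
Since $\zeta_0\circ\pi$ is normal, $\zeta_1(1)=\tau(p)>0$.
Let $D$ be the largest subprojection of $z$ with $[a,a]D=D$ for all $a\in U(Q)$.
Then $\zeta_1=D\zeta_1D$, and $\pi(a)D=\vartheta(a)D$ for $a\in Q$.

For admissible $f$ we put
\[
t_f(S):=\sum_i[S(m_i),m_i]D\quad\mbox{for }S\in f\langle P,e_Q\rangle f.
\]
This linear map is strongly continuous on bounded sets, because $\pi$ is normal on $z$.

\begin{clam}\label{cl:kms}
For $\theta\in f\cA f$ one has
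\[
t_{\bar f}(J\theta J)^*=t_f(\theta\Delta_f),\qquad t_f(\theta)\zeta_1=\zeta_1t_f(\theta\Delta_f).
\]
The second identity also holds for $\zeta_1^*$.
\end{clam}
\begin{proof}
For $a\in Q$ we have $[xa,y]D=[x,ya^*]D$.
It follows that $t_f(xe_Qy^*)=[x,y]D$ for $x,y\in P_f$.
So $[a,a]t_f(S)=t_f(aSa^*)$ for $a\in U(Q)$, and averaging gives $Dt_f(S)=t_f(S^\natural)$.
In particular,
\[
D\sum_j[\theta(n_j),n_j]D=t_f(\theta\Delta_f)=D\sum_j[n_j,\theta^*(n_j)]D.
\]
The left-hand side is the adjoint of $Dt_{\bar f}(J\theta J)=t_{\bar f}(J\theta J)$.
This proves the first identity.

For the second, note that $\sum_i[m_i,\theta^*(m_i)]D=t_f(\theta)$, and multiply Claim \ref{cl:expand} by $D$ on the right.
Finally, write the second identity for $\bar f$ and $J\theta J$ and take adjoints.
By the first identity and $\Delta_{\bar f}=J\Delta_f^{-1}J$, the result is the assertion for $\zeta_1^*$.
\end{proof}

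Let $\zeta:=(\zeta_1+\zeta_1^*)/2$, which is non-zero.
Put $\omega:=|\zeta|$ and $\xi:=\omega^{1/2}$; we normalize $\xi$ at the end.
The support $s$ of $\omega$ satisfies $s\leq D\leq z$, so (1) and (2) hold.

The expectation $E$ induces a normal $\pi(M)$-bimodular ucp map on $\cM$ that preserves $\zeta_0$, and hence $\zeta$.
By uniqueness of the Jordan decomposition, it preserves $\omega$.
Therefore $e\xi=\xi$.

\begin{clam}\label{cl:root}
One has $t_f(f)\xi=\xi\,t_f(\Delta_f^{1/2})$.
\end{clam}
\begin{proof}
We omit the subscript $f$.
By Claim \ref{cl:kms}, $t(\theta)\zeta=\zeta t(\theta\Delta)$ for all $\theta\in f\cA f$.
As $\Delta$ is invertible, every $t(\theta)$ commutes with $s$.
We work in the standard form $s\cH s$ of $s\cM s$, and denote by $\nabla$ the modular operator of $\omega$.

If $A,A'\in s\cM s$ satisfy $A\omega=\omega A'$, then
\[
\langle A\xi,S\xi\rangle=\langle S^*\xi,A'^*\xi\rangle=\langle\nabla^{1/2}A'\xi,\nabla^{1/2}S\xi\rangle\quad\mbox{for }S\in s\cM s.
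\]
That is, $\nabla A'\xi=A\xi$.

Write $\zeta=u\omega$, where $u$ is a self-adjoint unitary in the centralizer of $\omega$.
The self-adjoint unitary $U\colon\eta\mapsto u\eta u$ commutes with $\nabla$.
So $X:=U\nabla$ is self-adjoint and $|X|=\nabla$.
From $t(\theta)u\,\omega=\omega\,ut(\theta\Delta)$ and the preceding observation, we obtain $Xt(\theta\Delta)\xi=t(\theta)\xi$.
Hence, for every polynomial $g$,
\begin{equation}\label{eq:calculus}
g(X)t(\theta)\xi=t(\theta g(\Delta^{-1}))\xi.
\end{equation}
The norm of the right-hand side is at most a constant times the supremum of $|g|$ on the spectrum of $\Delta^{-1}$.
Thus the spectral measure of $X$ at $t(\theta)\xi$ has compact support.
By the Weierstrass theorem, \eqref{eq:calculus} holds for all continuous $g$.
Taking $g(\lambda)=|\lambda|^{1/2}$ and $\theta=\Delta^{1/2}$, we get
\[
\xi\,t(\Delta^{1/2})=\nabla^{1/2}t(\Delta^{1/2})\xi=t(f)\xi.\qedhere
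\]
\end{proof}

We now prove (3).
Let $y\in P_f$.
From $e\xi=\xi$ and (2),
\[
e\vartheta(y)t_f(f)\xi=\sum_i\pi(m_i)\vartheta(E_Q(m_i^*y))\xi=\pi(y)\xi.
\]
Let $R$ be right multiplication by $t_f(\Delta_f^{1/2})$, and put $Y:=e\vartheta(y)Re\in\cR$.
Claim \ref{cl:root} shows that $\pi(y)\xi=Y\xi$.
By Claim \ref{cl:kms}, $t_{\bar f}(\Delta_{\bar f}^{1/2})=t_f(\Delta_f^{1/2})^*$.
So the same computation for $y^*\in P_{\bar f}$ gives $\pi(y)^*\xi=Y^*\xi$.
For $T\in\cR'$ we conclude that
\[
\langle T\pi(y)\xi,\xi\rangle=\langle T\xi,Y^*\xi\rangle=\langle\pi(y)T\xi,\xi\rangle.
\]
Because of (1) and $\pi(M)\subset\cR'$, the elements $y\in P$ that satisfy (3) form a von Neumann subalgebra.
By Lemma \ref{lem:dense}, it is all of $P$.

Under the additional assumptions, we use the net of (AP) itself.
Then $\|\zeta_0\|\leq1=\zeta_0(1)$, so $\zeta_0$ is a state and $\omega=\zeta_0$.
Each $\mu_{\varphi_k}$ is invariant under $\id\otimes E_N$, since $Q\subset N$.
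Hence $(1\otimes e_N)\xi=\xi$.
\qed

\subsection{Vectors at infinity}
Call $\eta\in\cH$ \emph{left normal} if $x\mapsto\langle\pi(x)\eta,\eta\rangle$ is normal on $M$.
Right normal vectors are defined similarly.
Let $\cH_\infty$ be the space of all $\eta$ such that $(1\otimes K)\eta=0$ for every compact operator $K$ on $L^2(L)$.
Let $\cH_0$ be the closed subspace of $\cH_\infty$ consisting of the left and right normal vectors.

\begin{lem}\label{lem:escape}
The space $\cH_0$ is invariant under $\cR$ and $\pi(M)$.
If $Q\not\prec_MB$, then the vector $\xi$ of Theorem \ref{thm:weakcompact} belongs to $\cH_0$.
\end{lem}
\begin{proof}
The generators of $\cR$ and the elements of $\pi(M)$ preserve both kinds of normality.
The space $\cH_\infty$ is invariant under $B(L^2(\cN_0))\odot B(L^2(L))$.
By Kaplansky's theorem, $\pi(M)$ therefore maps left normal vectors of $\cH_\infty$ into $\cH_\infty$, and similarly on the right.
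This proves the first statement.

Let $K$ project onto the span of finitely many orthonormal elements $c_i\in L$, and write $(1\otimes K)\xi=\sum_i\xi_i\otimes c_i$.
Each $\xi_i$ is normal on $B$.
Since $\|\pi(x)(\xi_i\otimes c_i)\|^2=\langle E_B(c_i^*x^*xc_i)\xi_i,\xi_i\rangle$, the vector $(1\otimes K)\xi$ is left normal.
As $K$ increases, these vectors converge to the component $\xi'$ of $\xi$ orthogonal to $\cH_\infty$.
So $\xi-\xi'$ is left normal, and $\pi(M)(\xi-\xi')\subset\cH_\infty$.

For $a\in U(Q)$ and two such projections $K$ and $K'$, Theorem \ref{thm:weakcompact} (2) now gives
\begin{align*}
\|(1\otimes K)\xi\|&=\|(1\otimes K)\pi(a)\xi'\|\\
&\leq\|(1\otimes K)\pi(a)(1\otimes K')\xi\|+\|\xi'-(1\otimes K')\xi\|.
\end{align*}
The first term involves only the finitely many elements $E_B(c_i^*ac'_j)$.
It tends to $0$ along a net of unitaries witnessing $Q\not\prec_MB$.
Letting $K'$ increase, we get $(1\otimes K)\xi=0$.
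Finally, $\xi$ is right normal because it lies in the positive cone.
\end{proof}

\section{Crossed products by bi-exact groups}
Let $\Gamma$ be weakly amenable and bi-exact; see \cite{BO} for these notions.
Hyperbolic groups have both properties \cite{Oz04,Oz08}.
We use them in the following form.
\begin{itemize}
\item There are finitely supported functions $f_k\to1$ on $\Gamma$ whose Herz--Schur norms are at most some $\Lambda$.
Thus $L(\Gamma)$ satisfies (AP).
\item There is a map $\nu\colon\Gamma\to\mathrm{Prob}(\Gamma)$ such that $\|\nu(gxh)-g\nu(x)\|_1\to0$ as $x\to\infty$, for all $g,h\in\Gamma$.
\end{itemize}

\begin{prop}\label{prop:trivial}
Let $Q\subset P\subset M=B\vt L(\Gamma)$, with $Q$ amenable and quasi-regular in $P$.
If $Q\not\prec_MB$, then $P$ is amenable relative to $B$.
\end{prop}
\begin{proof}
Let $p\in Z(P'\cap M)$ be a non-zero projection and take $\xi$ from Theorem \ref{thm:weakcompact}.
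By Lemma \ref{lem:escape}, $\xi\in\cH_0$.
Let $p_0$ be the projection onto $\cH_0$, and put $\cR_0:=\cR p_0$.
The algebra $\mathcal B:=\langle M,e_B\rangle=B\vt B(\ell^2\Gamma)$ acts on $L^2(\cN_0)\otimes\ell^2\Gamma$.

Define an isometry $v\colon\ell^2\Gamma\to\ell^2\Gamma\otimes\ell^2\Gamma$ by
\[
v\delta_x:=\sum_{s\in\Gamma}\nu(x)(s)^{1/2}\,\delta_s\otimes\delta_{s^{-1}x}.
\]
For the left and right regular representations $\lambda$ and $\rho$, the operators $v\lambda_g\rho_h-(\lambda_g\otimes\rho_h)v$ are compact.
Put
\[
\Psi(T):=p_0(1\otimes v)^*(T\otimes1)(1\otimes v)p_0\quad\mbox{for }T\in\mathcal B.
\]
Compact operators annihilate $\cH_0$.
So $\Psi(x)=\pi(x)p_0$ for $x\in B\odot\C\Gamma$, and $\Psi(T)$ commutes with right multiplication by $\Gamma$.
It also commutes with $e$, with the left action of $\vartheta(P)$ and with the right action of $\cN_0$.
Since $\cH_0$ consists of right normal vectors, $\Psi(\mathcal B)$ commutes with $\cR_0$.

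Next we pass from $B\odot\C\Gamma$ to $M$.
Let $m_k$ be the Schur multiplier of $\mathcal B$ defined by $f_k$.
It maps $M$ into $B\odot\C\Gamma$.
It is a corner of a completely positive map $\mathcal B\to M_2(\mathcal B)$ of norm at most $2\Lambda$.
For $x_i\in M$ and $r_i\in\cR_0$, left normality gives $\sum_i\pi(x_i)r_i=\lim_k\sum_i\Psi(m_k(x_i))r_i$ strongly.
Hence
\[
\Big\|\sum_i\pi(x_i)r_i\Big\|\leq2\Lambda\Big\|\sum_ix_i\otimes r_i\Big\|_{\mathcal B\otimes_{\max}\cR_0}.
\]
So the product representation of $M\odot\cR_0$ on $\cH_0$ extends to its closure in $\mathcal B\otimes_{\max}\cR_0$.
By Arveson's theorem, it extends further to a ucp map on $\mathcal B\otimes_{\max}\cR_0$.
Its restriction $\Psi'$ to $\mathcal B$ is $M$-bimodular and commutes with $\cR_0$.

By Theorem \ref{thm:weakcompact}, the state $\langle\Psi'(\cdot)\xi,\xi\rangle$ on $\mathcal B$ is $P$-central and normal on $M$, and it takes the value $1$ at $p$.
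Since $p$ is arbitrary, a countable convex combination of such states is faithful on $Z(P'\cap M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thme:dichotomy}]
Put $P:=\QN_M(Q)''$ and suppose that $Q\not\prec_MB$.
Let $\beta\colon M\to M\vt L(\Gamma)$ be the dual coaction, $\beta(bu_g)=bu_g\otimes\lambda_g$.
We have $\|E_{M\otimes1}(\beta(a)(1\otimes\lambda_g^*))\|_2=\|E_B(au_g^*)\|_2$ for $a\in M$.
Hence $\beta(Q)\not\prec M\otimes1$.
By Proposition \ref{prop:trivial}, there is a $\beta(P)$-central state on $M\vt B(\ell^2\Gamma)$ that extends the trace of $M\vt L(\Gamma)$.

The map $\beta$ extends to a unital normal $*$-homomorphism from $\langle M,e_B\rangle$ into $M\vt B(\ell^2\Gamma)$.
It sends $u_gbe_Bu_h^*$ to $u_gbu_h^*\otimes e_{g,h}$, where $e_{g,h}$ are the matrix units.
Composing the state with this map, we see that $P$ is amenable relative to $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thme:solid}]
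For (1), take $B=\C$ and note that a diffuse algebra satisfies $Q\not\prec\C$.
For (2), suppose $Q\not\prec_MB$.
Then $\langle M,e_B\rangle$ has an $M$-central state.
Its restriction to $\ell^\infty(\Gamma)$ is an invariant mean, which is a contradiction.
\end{proof}

\section{Free models of C$^*$-tensor categories}
Let $\sC=(\sC_{rs})_{r,s\in\{0,1\}}$ be a rigid C$^*$-2-category with countably many simple objects, as in \cite[Section 6]{To}.
A tensor category is included by taking all $\sC_{rs}$ equal.
We omit the symbol $\otimes$ between objects, and write $\sC(U,V)$ for the morphisms from $U$ to $V$.

For $X\in\sC_{01}$, let $\Gamma_X$ be the matrix $(N_{Z,X}^Y)$ indexed by $Y\in\Irr(\sC_{01})$ and $Z\in\Irr(\sC_{00})$.
Then $\|\Gamma_X\|\leq d(X)$.
A standard invariant generated by $X$ is amenable if and only if equality holds \cite{Po94}.
A tensor category is amenable if and only if equality holds for every $X$ \cite{HI}.

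\subsection{The Fock space model}
We recall the construction of \cite{GJS} in the orthogonal form of \cite{JSW}; see \cite{BHP} for categories.
Our alphabet has two self-conjugate letters representing $\btr\in\sC_{00}$.
It also has a pair of letters $\ell\neq\bar\ell$, representing $Z$ and $\ovl Z$, for each non-trivial $Z\in\Irr(\sC_{00})$.
A word stands for the tensor product of its letters.
For $U,V\in\sC_{0r}$ put
\[
\cF(U,V):=\bigoplus_w\sC(U,wV),
\]
where $w$ runs over all finite words and the inner product comes from the categorical trace.

For $y\in\sC(U,w'V)$ and $x\in\sC(V,wW)$, the product $xy$ is a sum over $b\geq0$.
Its $b$-th term is $(1_{w'}\otimes x)\circ y$, followed by the standard contractions of the last $b$ letters of $w'$ with the first $b$ letters of $w$.
This term is zero unless the letters are conjugate in pairs.
The involution is the adjoint followed by the Frobenius map, and it is isometric.

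A one-letter element acts by a creation operator plus an annihilation operator, so it is bounded.
Such elements generate everything, together with the morphisms of $\sC$.
Taking weak closures, we get a W$^*$-category $M(U,V)\supset\sC(U,V)$.
It has a faithful normal trace with $L^2(M(U,V))=\cF(U,V)$, and normal functors $x\mapsto x\otimes1_Y$.

Put $N:=M(\btr,\btr)$.
The two trivial letters generate a copy $A$ of $L(\mathbb F_2)$ in $N$.
Split off the maximal strings of trivial letters at both ends of a word.
This shows that, as an $A$-bimodule, $\cF(U,V)$ is the sum of $\sC(U,V)\otimes L^2(A)$ and a multiple of the coarse bimodule.
Hence the $N$-central vectors of $\cF(U,V)$ are exactly the elements of $\sC(U,V)$.
Moreover $M(U,V)\neq0$ for all simple $U,V\in\sC_{0r}$.

As in \cite{GJS,BHP}, it follows that each $M(U,U)$ with $U\neq0$ is a II$_1$ factor.
The bimodules $H_U:=\cF(\btr,U)$, $U\in\sC_{00}$, form a fully faithful unitary tensor functor, up to reversing the order of tensor products.
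For $X\in\sC_{01}$,
\[
N\subset M:=M(X,X)\subset M_1:=M(X\ovl X,X\ovl X)
\]
is the beginning of the Jones tower of an extremal subfactor, whose standard invariant is the one generated by $X$.
Its Jones projection $e_N$ is the standard projection in $\sC(X\ovl X,X\ovl X)$.

\begin{lem}\label{lem:cmap}
The factor $M_1$ satisfies {\rm(AP)} with maps that commute with $E_M$ and whose cb norms tend to $1$.
\end{lem}
\begin{proof}
We use the formula for radial multipliers of \cite{HSS,HR}.
Put $V:=X\ovl X$ and $\mathcal T:=\prod_{U\in\Irr(\sC_{00})}B(\cF(U,V))$, which contains $M_1$.
An element of $\mathcal T$ acts naturally on $\cF(U,V)$ for every $U\in\sC_{00}$.
By Frobenius reciprocity, the span of the non-empty words in $\cF(U,V)$ is $\bigoplus_\ell\cF(\bar\ell U,V)$.
Let $\varrho(T)$ act by $T$ on these summands and by $0$ on the empty word.
Then $\varrho$ is a normal $*$-endomorphism of $\mathcal T$.

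Left multiplication by an element of word length $l$ is a sum of operators of type $(a,b)$ with $a+b=l$.
Such an operator $T$ replaces the last $b$ letters by $a$ letters, and $\varrho^n(T)$ is its restriction to the words of length at least $b+n$.

For $x\in\ell^2(\mathbb Z_{\geq0})$, extended by zero to $\mathbb Z$, let $D_{x,n}$ multiply the words of length $l$ by $x(l-n)$.
The normal map
\[
T\mapsto\sum_{n\in\mathbb Z}D_{x,n}\,\varrho^{\max(n,0)}(T)\,D_{y,n}
\]
has cb norm at most $\|x\|\|y\|$.
It multiplies an operator of type $(a,b)$ by $\sum_{j\geq0}x(a+j)y(b+j)$.
By linearity, a finitely supported function $\phi$ of the word length defines a multiplier of $M_1$ whose cb norm is at most the trace norm of the matrix $(\phi(a+b)-\phi(a+b+2))_{a,b\geq0}$.

For $\phi(l)=r^l$ with $0<r<1$, this matrix has trace norm $1$.
The matrices of the truncations of $\phi$ converge to it in trace norm.
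Let $r\to1$, truncate far out, and compose with the expectations onto the subalgebras generated by finitely many letters.
The resulting maps have the required form.
They multiply each word by a scalar, so they commute with $E_M$.
\end{proof}

\subsection{From weak compactness to amenability}

\begin{thm}\label{thm:free}
Let $P\subset M$ be a diffuse amenable subalgebra that is quasi-regular in $P_1:=P\vee\{e_N\}''$.
If $E_{P'\cap P_1}(e_N)=d(X)^{-2}1$, then $\|\Gamma_X\|=d(X)$.
\end{thm}
\begin{proof}
Apply Theorem \ref{thm:weakcompact} to $P\subset P_1\subset M_1$ with $B=\C$ and $p=1$.
By Lemmas \ref{lem:cmap} and \ref{lem:escape}, we get $\xi\in\cH_0$ with $(1\otimes e_M)\xi=\xi$.
We will read off a reversible mean for the random walk on $\Gamma_X$ from $\xi$.

For $Y\in\Irr(\sC_{01})$ and $Z\in\Irr(\sC_{00})$, put
\[
p(Y,Z):=\frac{d(Z)N_{Z,X}^Y}{d(X)d(Y)},\qquad q(Z,Y):=\frac{d(Y)N_{Z,X}^Y}{d(X)d(Z)}.
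\]
These are Markov kernels.
For a bounded function $F(Y,Z)$, put
\[
F'(Y):=\sum_Zp(Y,Z)F(Y,Z),\qquad F''(Z):=\sum_Yq(Z,Y)F(Y,Z).
\]
We regard $F'$ and $F''$ again as functions of $(Y,Z)$.

Let $\Pi_U^Y$ be the projection onto the $Y$-isotypic part of an object $U$.
For a word $w$ we define
\[
F_w:=\sum_{Y,Z}F(Y,Z)\,(\Pi_{wX}^Y\otimes1_{\ovl X})\,\Pi_{wX\ovl X}^Z\in\End(wX\ovl X).
\]
The normalized partial trace of $F_w$ over $\ovl X$ is $\sum_YF'(Y)\Pi_{wX}^Y$.
Since the normalized partial trace of $\Pi_{ZX}^Y$ over $X$ is $q(Z,Y)$, we also have
$(1_w\otimes e_N)F_w(1_w\otimes e_N)=F''_w(1_w\otimes e_N)$.

Give the letters weights $|\ell|=|\bar\ell|\in\mathbb N$, with finitely many letters of each weight.
Let $|w|$ be the total weight of a word $w=\ell_1\cdots\ell_n$.
Define a ucp map $\Theta$ into $B(L^2(M_1))$ by letting $\Theta(F)$ act on $\sC(X\ovl X,wX\ovl X)$ as composition with
\[
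\sum_{j=1}^n\frac{|\ell_j|}{|w|}\,1_{\ell_1\cdots\ell_{j-1}}\otimes F_{\ell_j\cdots\ell_n}.
\]
On the empty word we use $F_\emptyset$.
The two identities above become
\begin{equation}\label{eq:two}
e_M\Theta(F)e_M=e_M\Theta(F')e_M,\qquad e_N\Theta(F)e_N=\Theta(F'')e_N,
\end{equation}
where $e_N$ acts by left multiplication.

Each term of right multiplication by an element supported on a single word changes only an initial segment of $w$ of bounded weight.
It intertwines the operators $F_{\ell_j\cdots\ell_n}$ for which $\ell_j$ lies outside that segment.
Each term of left multiplication by such an element of $M$ changes only a final segment of bounded weight, and leaves the factor $\ovl X$ untouched.
By naturality of the projections $\Pi$, it intertwines the corresponding operators as well.
If $F$ depends only on $Z$, the same is true for left multiplication by elements of $M_1$.
In each case the commutator with $\Theta(F)$ has norm $O(|w|^{-1})$ on the summand of $w$, and different words have orthogonal images.
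So these commutators are compact.

Let $\Psi(F)$ be the compression of $1\otimes\Theta(F)$ to $\cH_0$.
The vectors of $\cH_0$ are normal on both sides.
Hence $\Psi(F)\in\cR'$ commutes with $\pi(M)$, and $\Psi(F'')$ commutes with $\pi(M_1)$.
Let $\Omega$ be the vector state of $\xi$, and put $\nu:=\Omega\circ\Psi$.
The first identity in \eqref{eq:two} gives $\nu(F)=\nu(F')$.

We next show $\nu(F)=\nu(F'')$.
Put $T:=\Psi(F)-\Psi(F'')$, and omit $\pi$ from the notation.
By \eqref{eq:two} we have $e_NTe_N=0$.
By Theorem \ref{thm:weakcompact} (3), for $u\in U(P)$,
\[
\Omega(Tue_Nu^*)=\Omega(u^*Tue_N)=\Omega(Te_N)=\Omega(e_NTe_N)=0.
\]
Averaging over $u$ and using normality, we get $0=\Omega(TE_{P'\cap P_1}(e_N))=d(X)^{-2}\Omega(T)$.

Approximate the mean $\nu$ by probability measures, and pass to convex combinations by the Hahn--Banach theorem.
Their marginals $a_k$ on $\Irr(\sC_{01})$ and $b_k$ on $\Irr(\sC_{00})$ satisfy
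\[
\sum_{Y,Z}|a_k(Y)p(Y,Z)-b_k(Z)q(Z,Y)|\to0.
\]
Therefore
\[
\frac{1}{d(X)}\langle\Gamma_Xb_k^{1/2},a_k^{1/2}\rangle
=\sum_{Y,Z}\big(a_k(Y)p(Y,Z)\,b_k(Z)q(Z,Y)\big)^{1/2}\to1.
\]
This shows $\|\Gamma_X\|=d(X)$.
\end{proof}

\begin{defn}\label{defn:restrict}
A free action $(H_U)_U$ of a tensor category on a II$_1$ factor $N$ \emph{restricts to a free action} on a subfactor $Q$ if the following holds.
There are a fully faithful unitary tensor functor $U\mapsto K_U$ into the $Q$-bimodules and $Q$-bimodular isometries $K_U\to H_U$.
These isometries are compatible with morphisms and tensor products, and they induce unitaries $K_U\otimes_QL^2(N)\to H_U$.
\end{defn}

After amplification to type II$_\infty$, this says that an inner perturbation of the action leaves the amplification of $Q$ invariant and acts freely on it.

\begin{proof}[Proof of Theorem \ref{thme:popa}]
(1). Let $\sC$ be the 2-category of the standard invariant, $X$ its generator, and $N\subset M$ the model above.
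Suppose that an extremal inclusion $Q\subset P$ of hyperfinite II$_1$ factors forms a non-degenerate commuting square with $N\subset M$.
Then $P_1=P\vee\{e_N\}''$ is the basic construction of $Q\subset P$, and $[P:Q]=d(X)^2$.
Since the index is finite, $P$ is quasi-regular in $P_1$.
Extremality means that $E_{P'\cap P_1}(e_N)=d(X)^{-2}1$ \cite{PP}.
By Theorem \ref{thm:free}, the standard invariant is amenable.

(2). Suppose that the action $(H_U)_U$ restricts to a free action on a hyperfinite subfactor $Q$.
The right dimension of $K_U$ equals that of $H_U$, which is $d(U)$.
By conjugation, its left dimension is also $d(U)$.
As the functor is fully faithful, every $K_U$ is extremal.
For any non-zero object $X$, the algebras of right $Q$-module endomorphisms
\[
P:=\End_Q(K_X)\subset M,\qquad P_1:=\End_Q(K_{X\ovl X})\subset M_1
\]
thus form the basic construction of the extremal inclusion $Q\subset P$, with Jones projection $e_N$.
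Theorem \ref{thm:free} gives $\|\Gamma_X\|=d(X)$.
Hence the category is amenable.
\end{proof}

\begin{rem}
Extremality cannot be omitted from Theorem \ref{thme:popa} (1).
In any subfactor of finite index greater than $1$, the Jones projections of a tunnel generate a hyperfinite inclusion that forms a non-degenerate commuting square.
For index greater than $4$ this inclusion is not extremal \cite{PP}.
\end{rem}

\end{document}
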